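\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\opH}{H}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
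\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Uz}{U_\zeta}
\newcommand{\uz}{u_\zeta}
\newcommand{\Uzgr}{U_\zeta(G_r)}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\ol}[1]{\overline{#1}}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}

\title[Frobenius--Lusztig kernels and Frobenius kernels]{Morita equivalences between Frobenius--Lusztig kernels and Frobenius kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple, simply-connected algebraic group over an algebraically closed field $k$ of characteristic $p$, and let $U_\zeta$ be the corresponding quantum group at an $\ell$-th root of unity $\zeta \in k$. Assume that $p$ and $\ell$ exceed the Coxeter number, and that $\ell$ satisfies the usual coprimality conditions. We prove for every $r \geq 0$ that the principal block of the Frobenius--Lusztig kernel $U_\zeta(G_r)$ is Morita equivalent to the principal block of the Frobenius kernel $G_{r+1}$, and that the principal blocks of $U_\zeta$ and $G$ are equivalent. The same holds for singular blocks of matching type. It follows that the cohomology rings of $U_\zeta(G_r)$ and $G_{r+1}$ are isomorphic. It also follows that the simple modules for the small quantum group in characteristic $p$ have their characteristic zero characters exactly when Lusztig's character formula holds for $G$.
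\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $G$ be a simple, simply-connected algebraic group over an algebraically closed field $k$ of characteristic $p>0$, and let $h$ be its Coxeter number. Much of what is known about rational $G$-modules was learned by comparing the first Frobenius kernel $G_1$ with Lusztig's small quantum group at a complex $\ell$-th root of unity. For $p,\ell > h$, Andersen, Jantzen and Soergel \cite{AJS} obtained the principal blocks of both, up to Morita equivalence, by base change from a single ring. In the same range, both cohomology rings are given by the functions on the nilpotent cone \cite{AJ,FP,GK}. These comparisons stop at $G_1$, because a quantum group in characteristic zero has no analogue of the higher Frobenius kernels.

Such analogues do exist if the root of unity $\zeta$ is taken in $k$. They are the Frobenius--Lusztig kernels $\uz = \Uz(G_0) \subset \Uz(G_1) \subset \cdots \subset \Uz$ studied by Drupieski \cite{Dru}. He classified their simple modules, bounded their complexity, and proved under some restrictions that $\opH^\bullet(\Uz(G_1),k)$ is finitely generated in types $A$ and $D$. Ngo \cite{Ngo} computed cohomology for these algebras when $G = SL_2$. Two problems are raised in \cite{Dru}. One is whether $\opH^\bullet(\Uzgr,k)$ is always finitely generated, as a conjecture of Etingof and Ostrik \cite{EO} predicts. The other is whether the characters of the simple $\uz$-modules can differ from those in characteristic zero.

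The Hopf algebras $\Uzgr$ and $\Dist(G_{r+1})$ have different dimensions, and only the second is cocommutative. In this paper we show that they nevertheless have the same principal block.

\begin{theorem} \label{thm:intro}
Suppose that $p > h$ and $\ell > h$, and that $\ell$ is odd, prime to the index of connection, and prime to $3$ in type $G_2$.
\begin{enumerate}
\item For every $r \geq 0$, the principal blocks of $\Uzgr$ and $G_{r+1}$ are Morita equivalent.
\item The principal blocks of finite-dimensional integrable $\Uz$-modules and of finite-dimensional rational $G$-modules are equivalent. The equivalence matches the Weyl, simple, and tilting modules that are labeled by the same alcove.
\item These equivalences commute with restriction and preserve the trivial module. In particular, there is an isomorphism of graded algebras
\[
\opH^\bullet(\Uzgr,k) \cong \opH^\bullet(G_{r+1},k).
\]
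\end{enumerate}
\end{theorem}

The full statement, Theorem \ref{thm:main}, also covers singular blocks and Frobenius twists. In the stated range it reduces both problems of \cite{Dru} to known theorems on algebraic groups. It also identifies the variety of $\opH^\bullet(\Uzgr,k)$ with the variety of commuting $(r+1)$-tuples of nilpotent elements in the Lie algebra of $G$.

\subsection{Organization}

Section \ref{sec:prelim} fixes notation and reduces Theorem \ref{thm:intro} to finding one $G$-equivariant isomorphism $\End_{\uz}(P) \cong \End_{G_1}(P')$, for suitable projective generators $P$ and $P'$. This way of passing between the small and the big quantum group goes back to Arkhipov and Gaitsgory \cite{AG}. It is the $G$-equivariance that gives access to the higher kernels. The comparison in \cite{AJS} keeps track only of a maximal torus.

In Section \ref{sec:hybrid} we study, in the quantum and the classical case at once, a deformed category $\cO$ for an algebra that has divided powers only on the positive side. The quantum version of this algebra is Gaitsgory's mixed, or hybrid, quantum group \cite{Gai}. The main point is that a quasi-logarithm $G \to \g$ \cite{KV} identifies the two Frobenius centers. In Section \ref{sec:whittaker} we embed the modules with a Verma flag into a category of lattices, and we compute the effect of Frobenius twists and translation functors. The answers are the same in both cases. Section \ref{sec:morita} contains the proof of the main theorem, and Section \ref{sec:applications} gives the applications.

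Several of the tools are taken from earlier work. Deforming the highest weight and checking statements in codimension one is the method of \cite{Soe,AJS}. Our embedding is a version of Soergel's functor $\V$, built from Kostant's Whittaker coinvariants \cite{Kos} with Sevostyanov's twist \cite{Sev}. On the classical side, Bezrukavnikov and Riche \cite{BR} used restriction to a Kostant section to relate wall-crossing functors to Soergel bimodules; see also \cite{Los1}. For quantum groups over the complex numbers, the hybrid category $\cO$ and Harish-Chandra bimodules have been related to the affine Hecke category, and to the noncommutative Springer resolution of \cite{BM}, by Losev \cite{Los2}, Situ \cite{Situ} and Vu \cite{Vu}. Parallel descriptions of the derived principal blocks of the complex quantum group and of $G$ are given in \cite{ABG} and \cite{AR}. For quantum groups in characteristic $p$, Elias and Losev \cite{EL} expressed multiplicities in type $A$ through $p$-Kazhdan--Lusztig polynomials. We do not know of an earlier Morita equivalence between $\Uzgr$ and $G_{r+1}$ for $r \geq 1$. Our proofs use neither sheaves on flag varieties nor the Hecke category.

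\section{Preliminaries} \label{sec:prelim}

\subsection{Weights and alcoves} \label{subsec:alcoves}

Let $T \subset G$ be a maximal torus, with root system $\Phi$, Weyl group $W$ and weight lattice $X$. Normalize the inner product so that short roots have square length $2$. Fix positive roots $\Phi^+$, and choose a total order on the simple roots $\alpha_i$. Write $\rho$ for the half-sum of $\Phi^+$, and $w_0$ for the longest element of $W$. Let $B = TN$ be the Borel subgroup with roots $\Phi^+$ and unipotent radical $N$. (This group is called $B^+$ in \cite{Dru}.) The Lie algebras of $G,B,N,T$ are $\g,\fb,\fn,\ft$. Everything is given its usual $\mathbb{F}_p$-structure.

Let $\zeta \in k$ be a primitive $\ell$-th root of unity, so that $p \nmid \ell$. \emph{The hypotheses of Theorem \ref{thm:intro} are in force throughout the paper.} Since $p > h$, the prime $p$ divides neither $|W|$ nor $[X:\Z\Phi]$, and the Killing form $\kappa$ on $\g$ is nondegenerate. An element $y \in \fn$ is \emph{regular} if all of its simple root coordinates are nonzero. The regular elements form one $B$-orbit, and they satisfy $[\fb,y] = \fn$ \cite{Spr}.

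Let $m \in \{\ell,p\}$. The group $\tW = X \rtimes W$ acts on $X$ by
\[
(t_\gamma w) \cdot_m \lambda = w(\lambda+\rho) - \rho + m\gamma.
\]
We usually omit the subscript $m$. Write $\ol{x} \in W$ for the image of $x \in \tW$, and set $W_a = \Z\Phi \rtimes W$. Let $\ol{C}_m$ be the set of $\mu \in X$ with $0 \leq (\mu+\rho,\beta^\vee) \leq m$ for all $\beta \in \Phi^+$.

Since $m$ is prime to $[X:\Z\Phi]$, we have $\tW \cdot \mu \cap (\mu + \Z\Phi) =W_a \cdot \mu$. For the same reason, the stabilizer $W_\mu$ in $\tW$ of $\mu \in \ol{C}_m$ is a standard parabolic subgroup of $W_a$. It embeds in $W$ as a reflection subgroup. We have $W_0 = 1$ and $W_{-\rho} = W$. For each simple reflection $s$ of $W_a$, fix $\mu_s \in \ol{C}_m$ with $W_{\mu_s} = \{1,s\}$. For the affine simple reflection, such a weight exists because $m-(h-1) \geq 2$ and the coefficients of the highest coroot include either $1$ or both $2$ and $3$.

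\subsection{Frobenius--Lusztig kernels} \label{subsec:kernels}

We define $\Uz$, $\uz$ and $\Uzgr$ as in \cite[\S 2.2]{Dru}. Thus $\Uz$ is the Lusztig form over $k$ with $K_i^\ell = 1$, and $\Uzgr$ is generated by the $E_i$, $F_i$, $K_i$ together with the $E_i^{(p^j\ell)}$ and $F_i^{(p^j\ell)}$ for $0 \leq j < r$. We treat two cases side by side:
\[
\begin{array}{llll}
\text{quantum case:} & m = \ell, & \bU = \Uz, & \bU_r = \Uzgr; \\
\text{classical case:} & m = p, & \bU = \Dist(G), & \bU_r = \Dist(G_{r+1}).
\end{array}
\]
Set $\bu = \bU_0$, $\bU_\infty = \bU$, $G_0 = 1$ and $G_\infty = G$. Let $\bu^+$ be the positive part of $\bu$.

The following facts hold in both cases; see \cite[\S\S 2.2, 3.1, 3.3--3.5]{Dru} and \cite[II.3, II.10]{Jan03}. The Hopf subalgebra $\bu$ is normal in $\bU$. The Frobenius morphism $\bU \to \Dist(G)$ induces isomorphisms $\bU_r//\bu \cong \Dist(G_r)$. We write $V^{[1]}$ for the pullback of a module $V$ along this morphism. The Steinberg module $\St = L((m-1)\rho)$ is simple and projective for $\bu$, and it is free of rank one for $\bu^+$.

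Let $\cC_r$ be the category of finite-dimensional $\bU_r$-modules, which are assumed integrable if $r = \infty$. For $\mu \in \ol{C}_m$, let $\cC_r[\mu]$ consist of the modules all of whose $\bu$-composition factors have highest weight in $\tW \cdot \mu$. This is a direct summand of $\cC_r$; see Section \ref{subsec:center}. In $\cC_\infty$ we denote the Weyl, induced, simple, and indecomposable tilting modules by $\Delta(\lambda)$, $\nabla(\lambda)$, $L(\lambda)$, and $T(\lambda)$. A subscript $\zeta$ indicates the quantum case.

\subsection{Equivariant Morita theory}

If $Y$ and $Y'$ are modules for a Hopf algebra with antipode $\mathsf{s}$, then the Hopf algebra acts on the linear maps $f: Y \to Y'$ by $u.f = \sum u_{(1)} f \, \mathsf{s}(u_{(2)})$. Evaluation and composition are module homomorphisms. The invariants for a Hopf subalgebra are the maps that are linear for that subalgebra.

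\begin{lemma} \label{lem:morita}
Suppose that $P \in \cC_\infty[\mu]$ restricts to a projective generator of $\cC_0[\mu]$. Then $A = \End_{\bu}(P)$ is a rational $G$-algebra. For $0 \leq r \leq \infty$, the functor $\Psi = \Hom_{\bu}(P,-)$ is an equivalence from $\cC_r[\mu]$ to the category of finite-dimensional $G_r$-equivariant right $A$-modules. It commutes with restriction, and $\Psi(V^{[1]} \otimes Y) \cong V \otimes \Psi(Y)$.
\end{lemma}

\begin{proof}
By the normality of $\bu$, the group $G$ acts on $A$, and $\Psi(Y)$ is a $G_r$-equivariant right $A$-module. Conversely, if $M$ is such a module, then $M \otimes_A P$ is a quotient of the $\bU_r$-module $M^{[1]} \otimes P$. The natural maps $\Psi(Y) \otimes_A P \to Y$ and $M \to \Psi(M \otimes_A P)$ are equivariant, and they are bijective by ordinary Morita theory. The last sentence is clear.
\end{proof}

\section{Hybrid algebras} \label{sec:hybrid}

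\subsection{Definitions} \label{subsec:hybrid}

In the quantum case, let $\cA$ be the localization of $\Z[q,q^{-1}]$ at the kernel of $q \mapsto \zeta$. Let $\cH_\cA$ be the $\cA$-subalgebra of the generic quantum group generated by the $E_i^{(n)}$, $F_i$ and $K_i^{\pm 1}$. Our comultiplication is that of \cite{Jan96}:
\[
E_i \mapsto E_i \otimes 1 + K_i \otimes E_i, \qquad F_i \mapsto F_i \otimes K_i^{-1} + 1 \otimes F_i.
\]
In the classical case, let $\cA = \Z_{(p)}$, and let $\cH_\cA \subset U(\g_{\mathbb{Q}})$ be generated by the $E_i^{(n)}$, $F_i$ and $\alpha_i^\vee$. In both cases set $\cH = \cH_\cA \otimes_\cA k$.

The algebra $\cH$ is a Hopf algebra with a Hopf algebra map to $\bU$. It has a triangular decomposition $\cH = U^- \otimes \cH^0 \otimes U^+$, and also one in the opposite order. Here $U^+$ is the positive part of $\bU$, and $\cH^0$ is $k[K_i^{\pm 1}]$ or the symmetric algebra of $\ft$. The algebra $U^-$ is the negative part of the De Concini--Kac form, or the enveloping algebra of $\fn^-$.

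In both cases $U^-$ is a Noetherian domain, and the ordered monomials in the root vectors $F_\beta$ form a basis. The $F_\beta^m$ generate a central polynomial subalgebra $Z \subset U^-$, over which $U^-$ is free of rank $m^{|\Phi^+|}$. The augmentation ideal $Z_+$ maps to zero in $\bU$. For the quantum case see \cite[\S\S 1.7, 3.1]{DK}. The identities proved there hold over the image of $\cA$ in a cyclotomic field, and hence over $k$. In the quantum case we will also use that the Drinfeld pairing $\sigma$ between $U^+$ and $U^-$ is perfect on weight spaces. The divided power basis of $U^+$ and the monomial basis of $U^-$ are dual up to units \cite[8.29--8.30]{Jan96}.

Let $\cD = U^- \otimes \cH^0 \otimes \bu^+$ be the Hopf subalgebra of $\cH$ generated by $\cH^0$ and the $E_i$ and $F_i$. The composite $\cH \to \bU \to \Dist(G)$ has image $\Dist(N)$. By the triangular decomposition, its kernel is $\cH \cD_+$. So the $\cD$-invariants in any $\cH$-module form a $\Dist(N)$-module. In the other direction, a rational $B$-module $V$ gives an $X$-graded $\cH$-module $V^{[1]}$, in which $V_\gamma$ has degree $m\gamma$. We write $e_i^{(j)} \in \Dist(N)$ for the image of $E_i^{(mj)}$.

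\subsection{Deformed Verma modules}

In the quantum case, let $S$ be the completion of the group ring $k[X] = \bigoplus k\, e(\gamma)$ at its augmentation ideal, and set $a_\beta = e(\beta)-1$. In the classical case, let $S$ be the completed symmetric algebra of $\ft$, and set $a_\beta = \beta^\vee$. Then $S$ is a complete regular local ring on which $W$ acts. Let $\fm$ be its maximal ideal and $\K$ its field of fractions. The $a_\beta$ with $\beta \in \Phi^+$ are pairwise non-associate primes, and $(a_\beta)$ is the ideal of the fixed locus of $s_\beta$.

Let $R$ be a commutative Noetherian $S$-algebra. Define $\cO_R$ to be the category of $X$-graded $\cH \otimes R$-modules $Y$ that are finitely generated over $U^- \otimes R$ and satisfy the following condition. In the quantum case, $K_i$ acts on $Y_\lambda$ by $\zeta^{(\lambda,\alpha_i)} e(\alpha_i)$. In the classical case, $\alpha_i^\vee$ acts on $Y_\lambda$ by $(\lambda,\alpha_i^\vee) + a_{\alpha_i}$. Morphisms preserve the grading.

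The Verma module $M_R(\lambda)$ is free over $U^- \otimes R$ on its highest weight vector. We write $M(\lambda) = M_S(\lambda)$. A \emph{Verma flag} is a finite filtration whose factors are Verma modules. As usual, it can be arranged so that any given minimal weight among the factors occurs as the top quotient. If $Y$ has a Verma flag, then so do $V \otimes Y$ for $V \in \cC_\infty$ and $V^{[1]} \otimes Y$ for $V$ a finite-dimensional $B$-module. This follows from the tensor identity. Since $U^-$ is a domain, a nonzero map between Verma modules over a field is injective.

\begin{lemma} \label{lem:verma}
Let $\lambda \in X$.
\begin{enumerate}
\item The module $M_\K(\lambda)$ is simple with endomorphism ring $\K$, and every Verma flag in $\cO_\K$ splits.
\item Let $F$ be the residue field of the prime $(a_\beta)$. If $0 < n < m$ and $n \equiv (\lambda+\rho,\beta^\vee) \bmod m$, then there is a nonzero map $M_F(\lambda-n\beta) \to M_F(\lambda)$.
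\item If $n \geq 1$ and $n \equiv (\lambda+\rho,\alpha_i^\vee) \bmod m$, then there is a nonzero map $M_k(\lambda-n\alpha_i) \to M_k(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Shapovalov pairing $U^+_\eta \times M(\lambda)_{\lambda-\eta} \to M(\lambda)_\lambda = S$. Its determinant is a unit times
\[
\prod_{\beta \in \Phi^+} \prod_{n \geq 1} d_{\beta,n}^{\,\mathsf{p}(\eta-n\beta)}, \qquad
d_{\beta,n} = \begin{cases} e(2\beta)\, \zeta^{(\beta,\beta)((\lambda+\rho,\beta^\vee)-n)} - 1 & \text{(quantum case)}, \\ a_\beta + (\lambda+\rho,\beta^\vee) - n & \text{(classical case)}, \end{cases}
\]
where $\mathsf{p}$ is Kostant's partition function. This is the formula of \cite[Proposition 1.9]{DK}, or Shapovalov's formula \cite{Jan77}, computed over $\cA$ and then specialized. The factorials in those formulas disappear because $U^+$ has a divided power basis and $U^-$ has a basis of ordinary powers. One can confirm this on the leading term, which in the quantum case is given by the determinant of $\sigma$.

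The factor $d_{\beta,n}$ is a unit unless $n \equiv (\lambda+\rho,\beta^\vee) \bmod m$, and then it is a unit multiple of $a_\beta$. So the pairing is nondegenerate over $\K$, and $M_\K(\lambda)$ is simple. Let $Y \in \cO_\K$ have a Verma flag, and let $\lambda$ be a maximal weight of $Y$. The submodule generated by $Y_\lambda$ is a direct sum of copies of $M_\K(\lambda)$. By nondegeneracy, the submodule $\{y : (U^+y)_\lambda = 0\}$ is a complement to it. Now (1) follows by induction.

In the situation of (2), the determinant vanishes over $F$ exactly when $\eta \geq n\beta$. So $\lambda-n\beta$ is the highest weight of the radical of the pairing, which is a submodule. For (3), let $v$ be the highest weight vector. For each $j \geq 1$, the usual commutation formula shows that $E_i^{(j)} F_i^n v$ is a multiple of the (quantum) integer $(\lambda+\rho,\alpha_i^\vee)-n$, which vanishes in $k$.
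\end{proof}

\subsection{The Harish-Chandra center} \label{subsec:center}

In the classical case, the Harish-Chandra isomorphism identifies $k[\ft^*]^W$ with $U(\g)^G$ \cite[\S 9]{Jan98}. This gives a map from $k[\ft^*]^W$ to the center of $\cH$, with image in $\cD$.

In the quantum case there is a similar map from $k[\Z\Phi]^W$. To the Weyl character of a dominant $\lambda \in \Z\Phi$ one associates the central element of the generic quantum group that represents the quantum trace on the Weyl module \cite[6.23--6.26]{Jan96}. This element lies in the De Concini--Kac form over $\cA$. To see this, expand it using the divided power bases on the Weyl module and their duals under $\sigma$.

A $W$-invariant function acts on $M(\lambda)$ by its value at the $S$-point
\[
\beta \mapsto \zeta^{2(\lambda+\rho,\beta)} e(2\beta), \qquad \text{respectively} \qquad \beta^\vee \mapsto (\lambda+\rho,\beta^\vee) + a_\beta.
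\]
Two weights give the same central character modulo $\fm$ exactly when they lie in the same $\tW$-orbit. The completion of the invariant ring at the central character of $\mu \in \ol{C}_m$ is identified, by means of this $S$-point, with $S^{W_\mu}$.

An object of $\cO_R$ has a finite filtration by highest weight modules. So the center acts on it through a finite $S$-algebra, and $S$ is complete. Therefore $\cO_R$ is a direct sum of subcategories $\cO_R[\mu]$, one for each $\tW$-orbit, and $\cC_r$ is the direct sum of the $\cC_r[\mu]$. Let $\pr_\mu$ be the projection. The ring $S^{W_\mu}$ acts naturally on $\cO_R[\mu]$. We write this action on the right. Then
\begin{equation} \label{eq:rightaction}
g \in S^{W_\mu} \text{ acts on } M(x \cdot \mu) \text{ by the scalar } \ol{x}(g) \qquad (x \in \tW).
\end{equation}

For $\mu \in \ol{C}_m$, let $V_\mu \in \cC_\infty$ be the simple module with extremal weight $\mu$. Define the translation functors
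\[
T_0^\mu = \pr_\mu(V_\mu \otimes -): \cO_R[0] \to \cO_R[\mu], \qquad T_\mu^0 = \pr_0(V_\mu^* \otimes -) : \cO_R[\mu] \to \cO_R[0].
\]
They are exact and biadjoint, they commute with base change, and they preserve modules with a Verma flag. By the tensor identity and \cite[Lemma II.7.7]{Jan03}, we have $T_0^\mu M(x \cdot 0) \cong M(x \cdot \mu)$. Similarly, the Verma factors of $T_\mu^0 M(x \cdot \mu)$ are the $M(y \cdot 0)$ with $y \in xW_\mu$, each occurring once. For a simple reflection $s$, set $\Theta_s = T_{\mu_s}^0 T_0^{\mu_s}$.

\subsection{The Frobenius center}

Set $Z_S = Z \otimes S$. The next proposition shows that this algebra looks the same in both cases. In the quantum case it is a form of the quantum coadjoint action of \cite{DKP}.

\begin{proposition} \label{prop:frobcenter}
There is a point $\bt \in \ft(S)$ that identifies $S$, $W$-equivariantly, with the completed local ring of $\ft$ at $0$. There is also an $S$-algebra isomorphism from $Z_S$ to the coordinate ring $S[\bt+\fn]$ with the following properties, where $B$ acts on $\bt+\fn$ by the adjoint action. Elements of degree $m\gamma$ correspond to functions of weight $\gamma$, and on every object of $\cO_R$ we have
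\begin{equation} \label{eq:commutation}
E_i^{(n)} z = \sum_{j \geq 0} (e_i^{(j)} . z) \, E_i^{(n-mj)} \qquad (z \in Z_S).
\end{equation}
\end{proposition}

\begin{proof}
Consider the classical case first. The elements $y^p - y^{[p]}$ generate the $p$-center of $U(\g)$, which $\kappa$ identifies $G$-equivariantly with $k[\g]^{[1]}$. On an object of $\cO_R$, the generators with $y \in \fn$ act as zero. The generator with $y = \alpha_i^\vee$ acts as $a_{\alpha_i}^p - a_{\alpha_i}$. Define $\bt$ by $\kappa(\bt,\alpha_i^\vee) = a_{\alpha_i}^p - a_{\alpha_i}$. These elements form a regular system of parameters for $S$, and the definition is $W$-equivariant. Now $k[\g] \otimes S$ acts through its quotient $S[\bt+\fn] \cong Z_S$, and \eqref{eq:commutation} expresses the equivariance of the $p$-center.

Now consider the quantum case. The Frobenius morphism kills exactly those divided power monomials whose exponents are not all divisible by $\ell$ \cite[35.1.7, 41.1.9]{Lus}. So $\sigma$ identifies $Z$ with the graded dual $k[N]$ of $\Dist(N)$. Under this identification, the comultiplication of $Z$ is dual to the opposite multiplication of $\Dist(N)$, up to the usual factors $K_\nu^{-1}$. For $x$ and $y$ in the positive and negative Borel subalgebras, we have the relation \cite[Lemma 2.1.3]{Tan}
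\[
xy = \sum \sigma(x_{(1)},y_{(1)}) \, \sigma(x_{(3)},\mathsf{s}(y_{(3)})) \, y_{(2)} x_{(2)}.
\]
Take $x = E_i^{(n)}$ and $y = z \in Z$. Only the terms in which $x_{(1)}$ and $x_{(3)}$ have degree divisible by $\ell$ survive, and in these terms all powers of $\zeta$ are trivial. We obtain
\begin{equation} \label{eq:double}
E_i^{(n)} z = \sum_{a,c \geq 0} (-1)^c K_i^{\ell(c-a)} \, z_{a,c} \, E_i^{(n-\ell a-\ell c)}, \qquad z_{a,c}(u) = z\big(e_i^{(c)} u \, e_i^{(a)}\big).
\end{equation}

Define $\tau \in T(S)$ by $\gamma(\tau) = e(\ell\gamma)$. Then $K_i^\ell$ acts on $\cO_R$ as $\alpha_i(\tau)$. Let $x_i(\epsilon)$ be the root subgroup of $N$ for $\alpha_i$. The generating function $\sum (-1)^c \epsilon^{a+c} \alpha_i(\tau)^{c-a} z_{a,c}$ takes $u \in N$ to
\[
z\big( \tau x_i(\epsilon)^{-1} \tau^{-1} \cdot u \cdot \tau^{-1} x_i(\epsilon) \tau \big).
\]
Identify $N$ with the coset $\tau^{-2}N \subset B$ by $u \mapsto \tau^{-1} u \tau^{-1}$. The displayed substitution then becomes conjugation by $x_i(\epsilon)^{-1}$. So $Z_S \cong S[\tau^{-2}N]$, and \eqref{eq:commutation} holds with $B$ acting by conjugation.

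It remains to pass to the Lie algebra. Define $\psi: G \to \g$ by $\kappa(\psi(g),y) = \tr(\Ad(g) \ad(y))$. This map is $G$-equivariant, $\psi(1) = 0$, and its differential at $1$ is the identity. Let $g \in B$. The trace vanishes for $y \in \fn$, and for $y \in \ft$ it depends only on the image of $g$ in $T$. So $\psi$ maps $T$ to $\ft$, and maps $tN$ to $\psi(t) + \fn$ for $t \in T$.

Set $\bt = \psi(\tau^{-2})$. Since $p \nmid 2\ell$, this point has the required property. The map $\psi^*: S[\bt+\fn] \to S[\tau^{-2}N]$ is $B$-equivariant, and corresponding weight spaces are free of the same finite rank. Modulo $\fm$, it is induced by $\psi: N \to \fn$, which is bijective on tangent spaces at $1$. So $\psi^*$ is an isomorphism by the graded Nakayama lemma.
\end{proof}

From now on we use $\bt$ to identify the rings $S$ of the two cases with each other, and likewise the rings $Z_S$.

By \eqref{eq:commutation}, the action of $Z_S$ commutes with that of $\cD$. Let $\fM = \fm Z_S + Z_+ Z_S$. This is the maximal ideal of the point $0 \in \fb$, so it is $B$-stable. For $Y \in \cO_S$, the quotient $\ol{Y} = Y/\fM Y$ is a finite-dimensional $\cH$-module on which $\cD$ acts through $\bu$. For example, $\ol{M(\lambda)}$ is a baby Verma module, and $\ol{M((m-1)\rho)} \cong \St$.

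If $V \in \cC_\infty$, then $Z_+$ kills $V$. By the form of the comultiplication, $Z_S$ then acts on $V \otimes Y$ through the second factor. Hence the functor $Y \mapsto \ol{Y}$ commutes with translation functors.

\subsection{Equivariant Hom spaces}

For $Y,Y' \in \cO_S$, let $\Hom_\cD(Y,Y')$ be the space of all $\cD \otimes S$-linear maps, not necessarily of degree zero. It is a $Z_S$-module. It is graded by $mX$, with degrees bounded above, and $\Dist(N)$ acts on it. After dividing the degrees by $m$, it is therefore a rational $B$-module. For every finite-dimensional $B$-module $V$ we have
\begin{equation} \label{eq:internalhom}
\Hom_B(V,\Hom_\cD(Y,Y')) = \Hom_{\cO_S}(V^{[1]} \otimes Y,Y').
\end{equation}
Composition is $B$-equivariant. The map $Z_S \to \End_\cD(Y)$ is $B$-equivariant by \eqref{eq:commutation}.

\begin{lemma} \label{lem:reduction}
Let $\cP$ be obtained from $M((m-1)\rho)$ by applying translation functors, and let $Y \in \cO_S$ have a Verma flag. Then the natural map
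\[
\Hom_\cD(\cP,Y)/\fM \Hom_\cD(\cP,Y) \to \Hom_{\bu}(\ol{\cP},\ol{Y})
\]
is an isomorphism of $B$-modules.
\end{lemma}

\begin{proof}
The adjunctions between translation functors are valid for $\cD$-linear maps, are $Z_S$-linear, and are compatible with reduction modulo $\fM$. So we may assume that $\cP = M((m-1)\rho)$ and $Y \in \cO_S[-\rho]$. Then $\Hom_\cD(\cP,Y)$ is the sum of the components of $Y^{\bu^+}$ with degree in $-\rho + mX$. The space $\Hom_\bu(\St,\ol{Y})$ has the same description in terms of $\ol{Y}$.

Each Verma factor of $Y$ has highest weight in $-\rho+mX$, so its reduction is isomorphic to $\St$ as a $\bu$-module. By the graded Nakayama lemma and a comparison of $Z_S$-ranks, this factor is free of rank one over $\bu^+ \otimes Z_S$. Hence $Y$ is free over $\bu^+ \otimes Z_S$, and taking $\bu^+$-invariants commutes with reduction modulo $\fM$.
\end{proof}

\section{The Whittaker functor} \label{sec:whittaker}

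\subsection{Construction}

In the quantum case we have $X/\ell X \cong \Z\Phi/\ell\Z\Phi$. So there are additive maps $c_i: X \to \Z/\ell\Z$ with $c_i(\alpha_j) = (\alpha_i,\alpha_j)$ for $j<i$, and $c_i(\alpha_j) = 0$ for $j \geq i$. In the classical case, take $c_i = 0$ and read all powers of $\zeta$ as $1$. For $Y \in \cO_R$, define
\[
\V Y = Y \big/ \big\langle F_i y - \zeta^{c_i(\lambda)} y : y \in Y_\lambda,\ \lambda \in X,\ \text{all } i \big\rangle .
\]

Here is another description. Variables $t_i$ with $t_i t_j = q^{(\alpha_i,\alpha_j)} t_j t_i$ for $i<j$ satisfy the quantum Serre relations, by the $q$-binomial theorem. So $F_i \mapsto t_i$ defines a homomorphism from $U^-$ to the corresponding skew polynomial ring. (In the classical case put $q=1$.) Through this ring, $U^-$ acts on the right on a vector space $\mathsf{W}$ with basis $\{w_\lambda : \lambda \in X\}$, by the rule $w_{\lambda-\alpha_i} F_i = \zeta^{c_i(\lambda)} w_\lambda$. Give $w_\lambda$ degree $-\lambda$. Then $\V Y$ is the degree zero part of $\mathsf{W} \otimes_{U^-} Y$.

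It follows that $\V$ commutes with base change, that $\V M_R(\lambda)$ is free of rank one on the image of the highest weight vector, and that $\V$ is exact on modules with a Verma flag.

A homogeneous element of $Z$ maps to a scalar multiple of a monomial in the $t_i^m$, and $w_{\lambda-m\alpha_i} t_i^m = w_\lambda$. So $Z_S$ acts on every $\V Y$ through a single $S$-algebra map $Z_S \to S$. We regard this map as a point
\[
\chi \in (\bt+\fn)(S).
\]
It takes the value $1$ on $F_i^m$, which is a unit multiple of the $\alpha_i$-coordinate. So the reduction of $\chi$ modulo $\fm$ is regular in $\fn$. By Nakayama's lemma we get $[\fb \otimes S,\chi] = \fn \otimes S$. Thus
\begin{equation} \label{eq:smooth}
\text{the orbit map } B \to \bt+\fn,\ b \mapsto \Ad(b)\chi, \text{ is smooth over } S.
\end{equation}

\subsection{Full faithfulness}

\begin{lemma} \label{lem:faithful}
Let $F$ be the residue field of a prime ideal of $S$. Then $\V$ is faithful on modules in $\cO_F$ with a Verma flag. In particular, it takes each nonzero map between Verma modules over $F$ to an isomorphism.
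\end{lemma}

\begin{proof}
We first show that a nonzero submodule $Y$ of $M_F(\lambda)$ has nonzero image in $\V M_F(\lambda)$. Let $I \subset Z \otimes F$ be the annihilator of $M_F(\lambda)/Y$. The submodule $Y$ is a nonzero left ideal in the domain $U^- \otimes F$, which is finite over its central subring $Z \otimes F$. So $Y$ meets this subring, and $I \neq 0$.

The ideal $I$ is graded. It is stable under each $e_i^{(j)}$, by \eqref{eq:commutation} with $n = mj$ and induction on $j$. So $I$ is $B$-stable. By \eqref{eq:smooth}, the orbit of $\chi$ is dense in $\bt+\fn$ over $F$. Hence some $z \in I$ has $z(\chi) \neq 0$. If $v$ is the highest weight vector, then $zv \in Y$ has nonzero image in $\V M_F(\lambda)$.

Now let $f: Y \to Y'$ be a nonzero map between modules with Verma flags. Let $Y''$ be the smallest term in a Verma flag of $Y'$ that contains $f(Y)$. Then $Y$ has nonzero image in the top Verma factor of $Y''$. By the previous paragraph, $\V Y \to \V Y''$ is nonzero. Since $\V Y'' \to \V Y'$ is injective, we get $\V f \neq 0$.
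\end{proof}

\begin{definition}
A \emph{lattice} on $\tW/W_\mu$ is a free $S$-module $\Lambda$ of finite rank, with a decomposition $\Lambda \otimes_S \K = \bigoplus_{x \in \tW/W_\mu} \Lambda^x$. We require that $\Lambda$ be stable under the right action of $S^{W_\mu}$ in which $g$ acts on $\Lambda^x$ by $\ol{x}(g)$. A morphism of lattices is an $S$-linear map that respects the decompositions.
\end{definition}

This notion depends only on $S$ and the subgroup $W_\mu$, so it is the same in the two cases. Suppose $Y \in \cO_S[\mu]$ has a Verma flag. By Lemma \ref{lem:verma}(1) and \eqref{eq:rightaction}, the module $\V Y$ is a lattice on $\tW/W_\mu$. Its $x$-component is $\V$ applied to the $M_\K(x \cdot \mu)$-isotypic part of $Y \otimes_S \K$.

\begin{proposition} \label{prop:fullyfaithful}
The functor $\V$ from modules in $\cO_S[\mu]$ with a Verma flag to lattices on $\tW/W_\mu$ is fully faithful.
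\end{proposition}

\begin{proof}
By Lemma \ref{lem:verma}(1), the functor is bijective on morphisms after tensoring with $\K$. In particular it is faithful. Let $\varphi: \V Y \to \V Y'$ be a morphism, and let $f: Y \otimes_S \K \to Y' \otimes_S \K$ be the map with $\V f = \varphi$. Choose $0 \neq a \in S$, minimal under divisibility, such that $af(Y) \subseteq Y'$. Suppose a prime element $\pi$ divides $a$. Since $Y'$ is free over $S$, the map $af$ is nonzero over the residue field of $(\pi)$. But $\V(af) = a\varphi$ is zero over that field, contradicting Lemma \ref{lem:faithful}. So $a$ is a unit.
\end{proof}

\subsection{Frobenius twists}

No root vanishes on $\bt$, so the map $N \to \bt+\fn$, $u \mapsto \Ad(u)\bt$, is an isomorphism over $\K$. Let $b_\chi \in N(\K)$ be the element with $\Ad(b_\chi)\bt = \chi$. For a finite-dimensional $B$-module $V$ and a lattice $\Lambda$, define $V *_\chi \Lambda$ to be $V \otimes \Lambda$ with the decomposition
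\begin{equation} \label{eq:twistlattice}
(V *_\chi \Lambda)^x = \bigoplus_{\gamma \in X} b_\chi(V_\gamma \otimes \K) \otimes_\K \Lambda^{t_{-\gamma} x}.
\end{equation}

On $V^{[1]} \otimes Y$, the element $F_i$ acts as $1 \otimes F_i$, and $c_i$ vanishes on $mX$. So $\V(V^{[1]} \otimes Y) = V \otimes \V Y$ as quotients of $V \otimes Y$. This equality is natural in $V$ and $Y$, and it is compatible with tensor products of $B$-modules.

\begin{proposition} \label{prop:twist}
If $Y \in \cO_S[\mu]$ has a Verma flag, then $\V(V^{[1]} \otimes Y) = V *_\chi \V Y$ as lattices.
\end{proposition}

\begin{proof}
Work over $\K$. Let $\mathbf{b} \in N(Z \otimes \K)$ be the inverse of the isomorphism $u \mapsto \Ad(u)\bt$. It acts on $V \otimes Y$, with its matrix coefficients on $V$ acting on $Y$. This operator is invertible, preserves degrees, and commutes with $U^-$ and $\cH^0$.

For $0 \leq a < m$, set $\mathbf{E}(\epsilon) = \sum_j \epsilon^j E_i^{(a+mj)}$. This series acts on $V^{[1]} \otimes Y$ as $x_i(\epsilon) \otimes \mathbf{E}(\epsilon)$. By \eqref{eq:commutation}, on $Y$ we have $\mathbf{E}(\epsilon) z = (x_i(\epsilon).z) \, \mathbf{E}(\epsilon)$. Applying $x_i(\epsilon)$ to the matrix coefficients of $\mathbf{b}$ gives $x_i(\epsilon)^{-1} \mathbf{b}$. Therefore
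\[
(x_i(\epsilon) \otimes \mathbf{E}(\epsilon)) \circ \mathbf{b} = \mathbf{b} \circ (1 \otimes \mathbf{E}(\epsilon)).
\]
So $\mathbf{b}$ is an isomorphism $\bigoplus_\gamma V_\gamma^{[1]} \otimes Y \to V^{[1]} \otimes Y$ in $\cO_\K$, where $N$ acts trivially on each $V_\gamma$. Tensoring with $V_\gamma^{[1]}$ takes $M_\K(x \cdot \mu)$ to copies of $M_\K(t_\gamma x \cdot \mu)$. Since $\V\mathbf{b} = b_\chi \otimes 1$, the claim follows.
\end{proof}

\subsection{Translation functors}

Let $\mu \in \ol{C}_m$. If $\Lambda$ is a lattice on $\tW$, let $\pi_* \Lambda$ be the lattice on $\tW/W_\mu$ obtained by adding up the components in each coset. If $\Lambda$ is a lattice on $\tW/W_\mu$, set $\pi^* \Lambda = \Lambda \otimes_{S^{W_\mu}} S$. This is free over $S$, because $S$ is free over $S^{W_\mu}$ of rank $|W_\mu|$. For $y \in xW_\mu$, its $y$-component is the subspace of $\Lambda^x \otimes_{S^{W_\mu}} S$ on which each $g \in S$ acts from the right as $\ol{y}(g)$.

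\begin{proposition} \label{prop:translation}
On modules with a Verma flag, there are natural isomorphisms of lattices
\[
\V T_0^\mu \cong \pi_* \V \qquad \text{and} \qquad \V T_\mu^0 \cong \pi^* \V.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Translation onto the wall.} Let $v \in V_\mu$ be a nonzero vector of lowest weight $\nu$. The map $y \mapsto v \otimes y$ from $Y$ to $V_\mu \otimes Y$ is $U^-$-linear. Choose an additive map $c: X \to \Z/m\Z$ with $c(\alpha_i) = c_i(\nu)$. For $Y \in \cO_R[0]$, the rule $y \mapsto \zeta^{c(\lambda)} \pr_\mu(v \otimes y)$ on $Y_\lambda$ induces a natural map
\[
\eta_Y : \V Y \to \V T_0^\mu Y.
\]
By naturality over $\K$, it is a morphism of lattices $\pi_* \V Y \to \V T_0^\mu Y$ when $R = S$. By exactness and Nakayama's lemma, it suffices to show that $\eta$ is bijective on each $M_k(x \cdot 0)$.

Suppose first that $\ol{x}\mu = \nu$. Then $T_0^\mu M_k(x \cdot 0) = M_k(x \cdot 0 + \nu)$ is the top Verma factor of $V_\mu \otimes M_k(x \cdot 0)$. It is generated by the image of the tensor product of $v$ with the highest weight vector. So $\eta$ is bijective in this case. Every coset $W_a x$ contains an element of this kind.

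Next, let $f$ be one of the maps in Lemma \ref{lem:verma}(3). It is injective, so $T_0^\mu f$ is also a nonzero map between Verma modules. By Lemma \ref{lem:faithful}, both $\V f$ and $\V T_0^\mu f$ are bijective. So $\eta$ is bijective on the source of $f$ if and only if it is bijective on the target. The affine reflections with linear part some $s_{\alpha_i}$ generate $W_a$. Hence $\eta$ is bijective on every $M_k(x \cdot 0)$.

\textbf{Step 2.} \emph{Translation out of the wall.} Let $Y \in \cO_S[\mu]$. The unit $Y \to T_0^\mu T_\mu^0 Y$ and Step 1 give a morphism $\V Y \to \pi_* \V T_\mu^0 Y$. It is right $S^{W_\mu}$-linear, so it extends to a natural morphism of lattices $\pi^* \V Y \to \V T_\mu^0 Y$. By exactness, it suffices to prove that this is bijective for $Y = M(x \cdot \mu)$. Set $Q = T_\mu^0 M(x \cdot \mu)$, and let $b \in \V Q$ be the image of the generator of $\V M(x \cdot \mu)$.

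For $y \in xW_\mu$ and any $R$, adjunction gives
\begin{equation} \label{eq:homrankone}
\Hom(Q \otimes_S R, M_R(y \cdot 0)) \cong \End(M_R(x \cdot \mu)) = R.
\end{equation}
Let $f_y: Q \to M(y \cdot 0)$ correspond to the identity. By the naturality of $\eta$, the element $\V f_y(b)$ is a generator. Rescale $f_y$ so that $\V f_y(b) = 1$. The maps $\V f_y$ together embed $\V Q$ in $\prod_{y \in xW_\mu} S$. The image of $\pi^* \V M(x \cdot \mu)$ is the $S$-span $D$ of the tuples $(\ol{y}(g))_y$ with $g \in S$. Both $D \subseteq \V Q$ are free of rank $|W_\mu|$. So it suffices to prove that they agree at each prime $\fp$ of height one.

The inertia group of $\fp$ in $W$ is $\{1,s_\beta\}$ if $\fp = (a_\beta)$, and is trivial otherwise. By the Chinese remainder theorem, $D_\fp$ is all of $\prod S_\fp$ in the second case. In the first case, since $p \neq 2$, it consists of the tuples whose entries at $y$ and $y'$ are congruent modulo $\fp$ whenever $\ol{y}' = s_\beta \ol{y}$. We check that $\V Q$ satisfies these congruences.

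For such a pair, $y'y^{-1}$ is the reflection in a hyperplane through $x \cdot \mu$. So, after interchanging $y$ and $y'$ if necessary, $y \cdot 0 = y' \cdot 0 - n\beta$ with $0<n<m$ and $n \equiv (y' \cdot 0 + \rho,\beta^\vee) \bmod m$. Let $F$ be the residue field of $\fp$. Lemma \ref{lem:verma}(2) gives an injection $\theta: M_F(y \cdot 0) \to M_F(y' \cdot 0)$. By \eqref{eq:homrankone}, the map $\theta f_y$ is a nonzero multiple of $f_{y'}$ over $F$. By Lemma \ref{lem:faithful}, the map $\V\theta$ is bijective. So $\V f_y$ and $\V f_{y'}$ are proportional modulo $\fp$. They agree on $b$, and hence they are congruent modulo $\fp$.
\end{proof}

\section{Morita equivalences} \label{sec:morita}

In this section, fix $\mu \in \ol{C}_\ell$ and $\mu' \in \ol{C}_p$ with $W_\mu = W_{\mu'}$. When the two cases are being compared, a prime marks the classical one.

\subsection{Projective generators}

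For each $w \in W$, choose $x_w \in W_a$ such that $\ol{x}_w = w$ and $x_w \cdot 0 + \rho$ is antidominant. This condition does not depend on $m$. Write $x_w = w_0 s_1 \cdots s_d$, where the $s_j$ are simple reflections and $d$ is minimal. Define
\[
\cP_w = \Theta_{s_d} \cdots \Theta_{s_1} T_{-\rho}^0 M((m-1)\rho), \qquad \cP = \bigoplus_{w \in W} T_0^\mu \cP_w, \qquad P = \ol{\cP}.
\]
Define $\cP'$ and $P'$ in the classical case in the same way, using $\mu'$ and the same words.

\begin{lemma} \label{lem:generator}
The module $P$ is the restriction to $\cH$ of an object of $\cC_\infty[\mu]$, and it is a projective generator of $\cC_0[\mu]$. The same holds for $P'$. Moreover, $\V\cP \cong \V\cP'$ as lattices.
\end{lemma}

\begin{proof}
Reduction modulo $\fM$ commutes with translation. So $P$ is obtained from $\St$ by tensoring with objects of $\cC_\infty$ and projecting by central characters. Hence $P \in \cC_\infty[\mu]$, and $P$ is projective for $\bu$.

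We have $(m-1)\rho = t_\rho \cdot (-\rho)$, so the top Verma factor of $T_{-\rho}^0 M((m-1)\rho)$ is $M(t_\rho w_0 \cdot 0)$. If $xs \cdot 0 < x \cdot 0$, then $\Theta_s M(x \cdot 0)$ surjects onto $M(xs \cdot 0)$. A minimal gallery from the alcove of $w_0$ to another antidominant alcove crosses every wall in the downward direction. So $\cP_w$ surjects onto $M(t_\rho x_w \cdot 0)$, and $\cP$ surjects onto $M(t_\rho x_w \cdot \mu)$. These weights represent all classes of $\tW \cdot \mu$ modulo $mX$. Thus every simple object of $\cC_0[\mu]$ is a quotient of $P$.

By Proposition \ref{prop:translation}, both $\V\cP$ and $\V\cP'$ are obtained from the rank one lattice at $t_\rho W$ by the same sequences of functors $\pi^*$ and $\pi_*$.
\end{proof}

\subsection{Comparison of the two cases}

Let $\chi$ and $\chi'$ be the points of $(\bt+\fn)(S)$ that arise in the quantum and the classical case. Their reductions modulo $\fm$ are regular, and hence are conjugate under $B(k)$. By \eqref{eq:smooth} and Hensel's lemma, there exists $c \in B(S)$ with
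\[
\Ad(c)\chi' = \chi.
\]
Fix such an element. Then $b_\chi^{-1} c\, b_{\chi'} \in B(\K)$ centralizes $\bt$, so it lies in $T(\K)$. It follows from \eqref{eq:twistlattice} that
\begin{equation} \label{eq:ciso}
c \otimes 1 : V *_{\chi'} \Lambda \to V *_\chi \Lambda
\end{equation}
is an isomorphism of lattices, for all $V$ and $\Lambda$.

\begin{proposition} \label{prop:compare}
Let $(Y_j)$ be a family of modules with Verma flags in $\cO_S[\mu]$, and let $(Y_j')$ be such a family in $\cO_S'[\mu']$. Suppose we are given isomorphisms of lattices $\V Y_j \cong \V Y_j'$. Then there are $B$-equivariant, $Z_S$-linear isomorphisms
\[
\Hom_\cD(Y_i,Y_j) \cong \Hom_{\cD'}(Y_i',Y_j')
\]
that are compatible with composition.
\end{proposition}

\begin{proof}
Identify $\V Y_j$ and $\V Y_j'$ with a single lattice $\Lambda_j$. Let $V$ be a finite-dimensional $B$-module. By \eqref{eq:internalhom} and Propositions \ref{prop:fullyfaithful} and \ref{prop:twist}, we have
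\begin{align*}
\Hom_B(V,\Hom_\cD(Y_i,Y_j)) &= \Hom(V *_\chi \Lambda_i,\Lambda_j), \\
\Hom_B(V,\Hom_{\cD'}(Y_i',Y_j')) &= \Hom(V *_{\chi'} \Lambda_i,\Lambda_j).
\end{align*}
By \eqref{eq:ciso}, the rule $\varphi \mapsto \varphi \circ (c \otimes 1)$ is a bijection between the right-hand sides, and it is natural in $V$. A rational $B$-module is the union of its finite-dimensional submodules. So Yoneda's lemma gives an isomorphism of $B$-modules $\Hom_\cD(Y_i,Y_j) \cong \Hom_{\cD'}(Y_i',Y_j')$.

Let $\varphi_1 : V_1 *_\chi \Lambda_j \to \Lambda_l$ and $\varphi_2 : V_2 *_\chi \Lambda_i \to \Lambda_j$ be morphisms. Composition of $\cD$-linear maps corresponds to forming $\varphi_1 \circ (1 \otimes \varphi_2)$, which is defined on $(V_1 \otimes V_2) *_\chi \Lambda_i$. Since $c$ acts on $V_1 \otimes V_2$ as $c \otimes c$, our bijections preserve this operation.

Finally, let $\phi: V \to Z_S$ be a $B$-module map, extended $S$-linearly to $V \otimes S$. Its composite with $Z_S \to \End_\cD(Y_j)$ corresponds to the morphism $v \otimes y \mapsto \phi(v)(\chi)\,y$. Since
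\[
\phi(cv)(\chi) = \phi(v)(\Ad(c)^{-1}\chi) = \phi(v)(\chi'),
\]
the maps $Z_S \to \End_\cD(Y_j)$ and $Z_S \to \End_{\cD'}(Y_j')$ correspond to each other. Together with the compatibility with composition, this proves $Z_S$-linearity.
\end{proof}

\begin{corollary} \label{cor:algebra}
There is an isomorphism of $G$-algebras $\End_{\uz}(P) \cong \End_{G_1}(P')$. With respect to it, there are isomorphisms of $B$-equivariant right modules
\[
\Hom_{\uz}\big(P,\ol{M(x \cdot_\ell \mu)}\big) \cong \Hom_{G_1}\big(P',\ol{M'(x \cdot_p \mu')}\big) \qquad (x \in \tW).
\]
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:compare} to the family consisting of $\cP$ and all the Verma modules $M(x \cdot \mu)$. The lattices match by Lemma \ref{lem:generator}, and because a Verma module gives a lattice of rank one. Now reduce modulo $\fM$ and apply Lemma \ref{lem:reduction}. This gives $B$-equivariant isomorphisms of the required kind. A $B$-equivariant linear map between rational $G$-modules is $G$-equivariant, because $G/B$ is complete.
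\end{proof}

\subsection{The equivalences}

We now have everything needed for the main theorem.

\begin{theorem} \label{thm:main}
Let $\mu \in \ol{C}_\ell$ and $\mu' \in \ol{C}_p$ have the same stabilizer. Then there are $k$-linear equivalences
\[
\cE_r : \cC_r[\mu] \to \cC'_r[\mu'] \qquad (0 \leq r \leq \infty),
\]
from $\Uzgr$-modules to $G_{r+1}$-modules for finite $r$, and from integrable $\Uz$-modules to rational $G$-modules for $r = \infty$. They have the following properties.
\begin{enumerate}
\item They commute with the restriction functors.
\item If $V$ is a finite-dimensional $G_r$-module, then $\cE_r(V^{[1]} \otimes Y) \cong V^{[1]} \otimes \cE_r(Y)$ naturally.
\item If $x \in \tW$ and $x \cdot_\ell \mu$ is dominant, then $\cE_\infty \Delta_\zeta(x \cdot_\ell \mu) \cong \Delta(x \cdot_p \mu')$. The same holds for $L$, $\nabla$ and $T$.
\end{enumerate}
\end{theorem}

\begin{proof}
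Use Corollary \ref{cor:algebra} to identify $\End_{\uz}(P)$ and $\End_{G_1}(P')$ with one $G$-algebra $A$. By Lemmas \ref{lem:morita} and \ref{lem:generator}, both $\cC_r[\mu]$ and $\cC_r'[\mu']$ are equivalent to the category of finite-dimensional $G_r$-equivariant right $A$-modules. Let $\cE_r$ be the composite equivalence. Then (1) and (2) follow from Lemma \ref{lem:morita}.

For (3), note that $x \cdot_\ell \mu$ is dominant if and only if $x \cdot_p \mu'$ is dominant. Let $\lambda$ be one of these weights, and let $Y$ be a module in the corresponding category $\cC_\infty[\mu]$ or $\cC'_\infty[\mu']$. The universal properties of the Weyl module and the Verma module give natural isomorphisms
\[
\Hom_{\bU}(\Delta(\lambda),Y) \cong (Y_\lambda)^{U^+} \cong \Hom_{\bu}(\ol{M(\lambda)},Y)^B \cong \Hom_A\big(\Psi \ol{M(\lambda)},\Psi Y\big)^B.
\]
By Corollary \ref{cor:algebra}, the last expression is the same functor of $\Psi Y$ in both cases. So $\cE_\infty$ matches the Weyl modules.

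The other three families are determined by the Weyl modules. The simple module $L(\lambda)$ is the head of $\Delta(\lambda)$. The module $\nabla(\lambda)$ is characterized by $\dim \Hom(\Delta(\nu),\nabla(\lambda)) = \delta_{\nu,\lambda}$ and $\operatorname{Ext}^1(\Delta(\nu),\nabla(\lambda)) = 0$ for all $\nu$. The module $T(\lambda)$ is the indecomposable module that has both a good filtration and a Weyl filtration beginning with the submodule $\Delta(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Take $\mu = \mu' = 0$. Since $\Delta(0) = k$, parts (1) and (3) of Theorem \ref{thm:main} give $\cE_r(k) \cong k$ for all $r$. So $\cE_r$ restricts to an equivalence between the blocks containing $k$. The cohomology ring is the Yoneda algebra of $k$, which can be computed inside this block.
\end{proof}

\begin{remarks} \
\begin{enumerate}
\item If $\ell$ is large, then every $\mu' \in \ol{C}_p$ has a partner $\mu \in \ol{C}_\ell$, so every block of $G_{r+1}$ is a block of $\Uzgr$ up to Morita equivalence. Indeed, a facet contains a weight exactly when $m$ is a positive integer combination of the marks attached to its vertices. If this holds for $m=p$, then these marks are coprime, and it holds for all large $m$.
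\item We make no claim when $p \leq h$ or $\ell \leq h$. Some such hypothesis is needed for the statement on cohomology, because for $\ell < h$ the cohomology of the small quantum group is typically supported on a smaller nilpotent orbit closure \cite{BNPP}. We also do not claim that the equivalences respect arbitrary tensor products.
\end{enumerate}
\end{remarks}

\section{Applications} \label{sec:applications}

\subsection{Cohomology}

Take $\mu = \mu' = 0$. Let $\mathcal{N}_{r+1}$ be the variety of $(r+1)$-tuples of pairwise commuting nilpotent elements of $\g$.

\begin{theorem} \label{thm:cohomology}
Let $0 \leq r < \infty$, and let $M$ be a finite-dimensional $\Uzgr$-module.
\begin{enumerate}
\item There is an isomorphism $\opH^\bullet(\Uzgr,M) \cong \opH^\bullet(G_{r+1},\cE_r(\pr_0 M))$ of graded modules over $\opH^\bullet(\Uzgr,k) \cong \opH^\bullet(G_{r+1},k)$.
\item The algebra $\opH^\bullet(\Uzgr,k)$ is finitely generated, and $\opH^\bullet(\Uzgr,M)$ is a finite module over it.
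\item The maximal ideal spectrum of $\opH^{2\bullet}(\Uzgr,k)$ is homeomorphic to $\mathcal{N}_{r+1}$. In particular, the complexity of the trivial $\Uzgr$-module is $\dim \mathcal{N}_{r+1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Only the summand $\pr_0 M$ contributes to cohomology, so (1) follows from Theorem \ref{thm:main}. Friedlander and Suslin \cite{FS} proved the analogue of (2) for every finite group scheme, so (2) follows from (1). By \cite{SFB}, the spectrum of $\opH^{2\bullet}(G_{r+1},k)$ is homeomorphic to the scheme of homomorphisms from the $(r+1)$-st Frobenius kernel of the additive group to $G$. For $p>h$, exponentiation identifies the underlying variety of this scheme with $\mathcal{N}_{r+1}$ \cite{Sob}. Finally, by (2), the complexity of $k$ equals the Krull dimension of the cohomology ring.
\end{proof}

For example, $\dim \mathcal{N}_2 = \dim \g$ by a theorem of Premet \cite{Pre}. So the trivial $\Uz(G_1)$-module has complexity exactly $\dim \g$. The upper bound in \cite[\S 6.3]{Dru} is $2(\dim \g - \operatorname{rank} \g)$.

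\subsection{Characters of simple modules}

Let $\xi \in \mathbb{C}$ be a primitive $\ell$-th root of unity, and let $L_\xi(\lambda)$ be the simple module of highest weight $\lambda$ for the complex quantum group. Let $x \in \tW$ with $x \cdot 0$ dominant. Lusztig's character formula for the weight $x \cdot_m 0$ is an expression
\[
\sum_y c_{y,x} \ch \Delta(y \cdot_m 0),
\]
in which the $c_{y,x}$ are signed values at $1$ of affine Kazhdan--Lusztig polynomials. They do not depend on $m$. For $m = \ell$ this expression equals $\ch L_\xi(x \cdot_\ell 0)$; see \cite[II.H.12]{Jan03} and \cite{ABG}.

\begin{theorem} \label{thm:characters}
Let $x \in \tW$ with $x \cdot 0$ dominant. Then $\ch L_\zeta(x \cdot_\ell 0) = \ch L_\xi(x \cdot_\ell 0)$ if and only if the $G$-module $L(x \cdot_p 0)$ satisfies Lusztig's character formula. In particular, whether this equality holds does not depend on $\ell$ or $\zeta$.
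\end{theorem}

\begin{proof}
By Theorem \ref{thm:main}(3), the coefficients expressing $\ch L_\zeta(x \cdot_\ell 0)$ in Weyl characters are the same as those expressing $\ch L(x \cdot_p 0)$. Each of the two conditions says that these coefficients are the $c_{y,x}$.
\end{proof}

The weight $x \cdot_\ell 0$ is $\ell$-restricted exactly when $x \cdot_p 0$ is $p$-restricted, and the corresponding modules $L_\zeta(x \cdot_\ell 0)$ are the simple $\uz$-modules in the principal block. So the primes $p>h$ for which one of these modules has a new character are exactly the primes for which Lusztig's formula fails at a restricted weight in $\tW \cdot_p 0$.

\begin{corollary}
There is a constant $C>1$ with the following property. For all large $n$ there is a prime $p > C^n$ such that, in type $A_{n-1}$ and for every $\ell$ satisfying our hypotheses, some simple $\uz$-module in characteristic $p$ has a different character from its counterpart in characteristic zero.
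\end{corollary}

\begin{proof}
By Williamson's theorem \cite{Wil} and its appendix, Lusztig's conjecture for $SL_n$ fails for some prime $p > C^n$. By Steinberg's tensor product theorem, the formula then fails for a restricted weight; cf.\ \cite[II.8.22]{Jan03}. Now apply Theorem \ref{thm:characters}.
\end{proof}

\end{document}
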